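\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Loc}{\mathbf{L}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{Elastic waves in the plane and the determination of all three material parameters from one boundary arc}
\author{Claude}
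\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Neumann-to-Dirichlet map of a planar isotropic elastic body, known at one frequency on an arbitrarily small boundary arc, determines both Lam\'e parameters and the density. The first Lam\'e parameter and the density need only be bounded and measurable. The shear modulus is piecewise $C^{1,1}$ and may jump across unknown Lipschitz curves. No smallness or monotonicity is assumed. In particular the supports of the perturbations in the three parameters are determined separately, including their overlaps and cavities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A vibrating solid reveals its interior through the motion of its surface. In nondestructive testing and in geophysics one can usually reach only a small part of that surface, the material is discontinuous, and several of its parameters vary at once. We show that for a planar body the measurements determine the material in spite of these three difficulties.

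Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain, clamped on a closed and possibly empty set $\Gamma_D\subset\p\Omega$. The accessible part of the boundary is a nonempty open subset $\Gamma$ of $\Gamma_N:=\p\Omega\setminus\Gamma_D$. A load $g\in L^2(\Gamma)^2$, extended by zero and oscillating with angular frequency $\omega$, produces a displacement $u$ that solves the Navier equation
\begin{equation}\label{eq_bvp}
\begin{cases}
\nabla\cdot\sigma(u)+\omega^2\rho u=0&\text{in }\Omega,\\
\sigma(u)\nu=g&\text{on }\Gamma_N,\\
u=0&\text{on }\Gamma_D,
\end{cases}
\qquad \sigma(u):=2\mu\hat\nabla u+\lambda(\nabla\cdot u)I.
\end{equation}
Here $\hat\nabla u$ is the symmetric gradient, $\nu$ is the outer normal, $\lambda$ and $\mu$ are the Lam\'e parameters and $\rho$ is the density. The functions $\mu$, $\lambda+\mu$ and $\rho$ are bounded above and below by positive constants. Away from resonance frequencies the measurements are described by the local Neumann-to-Dirichlet map
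$$
\Lambda:L^2(\Gamma)^2\to L^2(\Gamma)^2,\qquad \Lambda g=u|_\Gamma .
$$

\medskip\noindent
Our starting point is the work of Eberle-Blick and Pohjola \cite{EP24b}. For a body with a constant background $\lambda_0,\mu_0,\rho_0$ they pose the problem of finding each of the sets
\begin{equation}\label{eq_supports}
\supp(\lambda-\lambda_0),\qquad\supp(\mu-\mu_0),\qquad\supp(\rho-\rho_0)
\end{equation}
from $\Lambda$. Working in $\R^3$ with perturbations of prescribed signs, they recover the union of these sets with its cavities filled in. With constant density and data on the whole boundary they also recover the second set in this sense. By analogy with scalar equations \cite{AL98}, they expect that one frequency cannot determine all three coefficients.

Our main result, Theorem \ref{thm_main}, says that in the plane it does. If $\omega\neq0$, then for every $\Gamma$
$$
\Lambda_1=\Lambda_2\quad\Longrightarrow\quad
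\lambda_1=\lambda_2,\quad\mu_1=\mu_2,\quad\rho_1=\rho_2\quad\text{a.e. in }\Omega ,
$$
provided that $\lambda_j,\rho_j\in L^\infty(\Omega)$ and that the $\mu_j$ are piecewise $C^{1,1}$. The curves along which $\mu_j$ jumps are not assumed to be known. Thus all three sets in \eqref{eq_supports} are determined, and the perturbations of $\lambda$ and $\rho$ may occupy arbitrary measurable sets and change sign. For $\omega=0$ we obtain both Lam\'e parameters. This is a uniqueness theorem in two dimensions. It gives no algorithm, and it covers neither $\R^3$ nor a shear modulus that is merely measurable.

\medskip\noindent
We next compare this with what is known. For the static planar problem, boundary determination is due to \cite{ANS91} and uniqueness near constant parameters to \cite{NU93}. The closest results are those of Imanuvilov and Yamamoto. They proved uniqueness for $\lambda,\mu\in C^{10}(\ov\Omega)$ with static data on the whole boundary \cite{IY15}, and with data on an arbitrary arc when $\mu$ is constant \cite{IY11}. To our knowledge Theorem \ref{thm_main} is new even for smooth coefficients, both because the data are local and because the density is recovered.

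In three dimensions the static problem was solved for nearly constant $\mu$ in \cite{NU03,ER02}, and recently for all smooth parameters in \cite{OA26a,DD26}. The density was added in \cite{DDDZ26}, at one frequency and for $\lambda,\mu\in C^{16}$, $\rho\in C^{15}$. These results use the whole boundary. Local data determine parameters that are piecewise constant on a known partition \cite{BHFVZ17}. Monotonicity methods \cite{EH21,EP24a,EP24b,GHP26,HX26} allow rough coefficients, and recover shapes of inclusions.

Uniqueness proofs in the plane usually rest on complex geometrical optics solutions with holomorphic phases. See \cite{Bu08,IUY10} for scalar equations, \cite{IY12} for local data and regular systems whose principal part is the Laplacian, and \cite{AGTU13} for Dirac systems with full data.

\medskip\noindent
Our proof does not use such solutions. Its main ideas are the following. We write the Navier equation as a first order system for $\db$ and $\p$ with bounded coefficients. Here $\lambda$ is never differentiated, a device also used for unique continuation \cite{DLW21}. We then enlarge, step by step, the region where two media with the same data agree. At a point of its frontier, quantitative Runge approximation \cite{RS19} gives an operator $T$ that sends local solutions of the first system to local solutions of the second. The plan of continuing equality by means of such a transfer operator and a mixed Green kernel appears in \cite{OA26b}, for smooth Riemannian metrics in dimensions $n\ge3$. A continuation argument for the linearized scalar problem is given in \cite{DKSU09}.

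The heart of the matter is to show that $T$ is multiplication by a matrix, and for this we use complex analysis in two variables. We adapt Berndtsson's curvature computation for families of Bergman spaces \cite{Be09} to weights that are plurisubharmonic both in $(x,y)$ and in $(x,\bar y)$. This gives a maximum principle which forces $T$ to be local. Restricting the kernel of $T$ to complex curves of the two kinds then shows that $T$ has order zero. So the two systems are gauge equivalent. For a scalar equation with two unknown coefficients this would be the end, since the gauge is a real obstruction. In elasticity $\lambda$, $\nabla\mu$ and $\rho$ can be read from different entries of the system, and the gauge turns out to be trivial. Jumps of $\mu$ are crossed with singular solutions \cite{Al90}. Following the idea of \cite{EP24b}, we take them divergence free to leading order, so that they do not see $\lambda$.

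\medskip\noindent
Section \ref{sec_defs} fixes the notation, and section \ref{sec_system} derives the first order system. In section \ref{sec_loc} we construct $T$ and prove that it is local, and in section \ref{sec_gauge} we identify it with a gauge. The main theorem is stated and proved in section \ref{sec_main}. The appendix contains some standard estimates.

\section{Definitions and other preliminaries}\label{sec_defs}

\noindent
We identify $\R^2$ with $\C$ and write $\p=\frac12(\p_1-i\p_2)$, $\db=\frac12(\p_1+i\p_2)$. The open disc with centre $x$ and radius $r$ is $B(x,r)$. Vector fields may be complex valued, the products $u\cdot v$ and $A:A'$ are bilinear, and we usually omit the number of components from function spaces. By $L^\infty_+$ we mean the real bounded functions with positive essential infimum.

We call $\mu$ \emph{piecewise $C^{1,1}$} if there is a compact set $\Sigma$, with $\p\Omega\subset\Sigma\subset\ov\Omega$, such that $\mu\in C^{1,1}_{loc}(\Omega\setminus\Sigma)$ and all but finitely many points of $\Sigma$ are regular. A point is \emph{regular} if, in suitable Cartesian coordinates, it has a rectangular neighbourhood $U$ with two properties. The set $\Sigma\cap U$ is a Lipschitz graph that divides $U$ into two Lipschitz domains $U^\pm$. On each of these that lies in $\Omega$, $\mu$ is the restriction of a function in $C^{1,1}(\R^2)$.

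A \emph{medium} is a triple $(\lambda,\mu,q)$ such that $\mu,\lambda+\mu\in L^\infty_+(\Omega)$, $\mu$ is piecewise $C^{1,1}$, and $q\in L^\infty(\Omega)$ is complex valued. Problem \eqref{eq_bvp} has $q=\omega^2\rho$. We set $Lu:=\nabla\cdot\sigma(u)+qu$ and
$$
\mathcal B(u,v):=\int_\Omega 2\mu\hat\nabla u:\hat\nabla v+\lambda\,\nabla\cdot u\,\nabla\cdot v-q\,u\cdot v\,dx,
\qquad \V:=\{u\in H^1(\Omega)^2:u|_{\Gamma_D}=0\}.
$$
A solution of \eqref{eq_bvp} is a $u\in\V$ with $\mathcal B(u,v)=\int_\Gamma g\cdot v\,dS$ for all $v\in\V$. By Korn's inequality the map $u\mapsto \mathcal B(u,\cdot)$ from $\V$ to $\V^*$ is Fredholm of index zero. The medium is \emph{non-resonant} if this map is injective, and we then denote its inverse by $\mathcal R$. For an open set $W\subset\Omega$ we let $\F(W)\subset\V^*$ consist of the functionals
$$
v\mapsto\int_W A:\nabla v+f\cdot v\,dx,\qquad A,f\in L^2(W).
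$$

\medskip\noindent
Much of the paper concerns first order systems for $\Psi=(\Psi_+,\Psi_-)$, with values in $\C^2\times\C^2$, given by
\begin{equation}\label{eq_P}
P\Psi:=D\Psi-V\Psi,\qquad D\Psi:=(\db\Psi_+,\p\Psi_-),
\end{equation}
where $V$ is a bounded measurable $4\times4$ matrix. A \emph{solution of $P$} is a $\Psi\in L^2_{loc}$ with $P\Psi=0$. The four $2\times2$ blocks of a matrix are indexed by pairs of signs. A \emph{Green operator} for $P$ on a disc $Z$ is a bounded operator $\G$ on $L^2(Z)$ such that
$$
P\G f=f,\quad f\in L^2(Z),\qquad\qquad\G P\varphi=\varphi,\quad\varphi\in C_c^\infty(Z).
$$
The second identity extends to compactly supported $\varphi\in H^1(Z)$. Extension by zero and restriction turn $\G$ into a Green operator on any smaller disc.

The following facts belong to the theory of generalized analytic functions \cite{Ve62}. Their proofs are recalled in the appendix.

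\begin{lem}\label{lem_basic}
\begin{enumerate}
\item[(a)] If $O$ is bounded and open, $w\in C(\ov O)$ is vector valued and $\db w\in L^\infty(O)$, then
$\max_{\ov O}|w|\le\max_{\p O}|w|+4\diam(O)\|\db w\|_{L^\infty}$.
\item[(b)] If a vector $w\in H^1_{loc}(Z)$ satisfies $|\db w|\le C_0|w|$ in a disc $Z$ with $6C_0\diam Z\le1$, then $|w|/2\le|h|\le2|w|$ for a holomorphic vector $h$.
\item[(c)] Solutions of $P$ belong to $W^{1,4}_{loc}\subset C^{1/2}_{loc}$, with interior bounds in terms of their $L^2$-norm.
\item[(d)] On a sufficiently small disc $Z$ there is an everywhere invertible matrix solution $\Theta$ of $P$. There is also a Green operator whose kernel $\Phi(x,y)$ is continuous for $x\neq y$, is a solution in $x$ there, and satisfies
$$
\Phi(x,y)=\frac1\pi\diag\Big(\frac{I}{x-y},\frac{I}{\bar x-\bar y}\Big)+O(|x-y|^{-1/2}).
$$
\end{enumerate}
\end{lem}

\noindent
Part (b) gives unique continuation from open sets for the inequality $|\db w|\le C|w|$. Applied to $(\Psi_+,\ov{\Psi_-})$, it also shows that solutions of $P$ satisfy Hadamard's three circles inequality in small discs, up to a factor $4$. A chain of discs then gives the following. If $\Psi$ is a solution in a connected open set $O$, which contains a compact set $\mathcal A$ and a disc $E_0$, then
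\begin{equation}\label{eq_holder}
\|\Psi\|_{L^2(\mathcal A)}\le C\|\Psi\|_{L^2(E_0)}^\theta\|\Psi\|_{L^2(O)}^{1-\theta},
\end{equation}
with $C$ and $\theta\in(0,1)$ independent of $\Psi$. As in \cite{RS19}, this is dual to Runge approximation with polynomial cost.

\begin{lem}\label{lem_runge}
Let $\G$ be a Green operator on $Z$ and let $B'\Subset Z$ be a disc. Let $\mathcal A$ be a compact set and $E_0$ a disc, both in $Z\setminus\ov{B'}$. There are $C,M>0$ such that for every $F\in L^2(\mathcal A)$ and $k\ge0$ there is an $f_k\in L^2(E_0)$ with
$$
\|\G F-\G f_k\|_{L^2(B')}\le e^{-k}\|F\|_{L^2},\qquad\|f_k\|_{L^2}\le Ce^{Mk}\|F\|_{L^2}.
$$
\end{lem}

\begin{proof}
The transposes satisfy $P^t\G^th=h$, and $-P^t=D+V^T$ is of the form \eqref{eq_P}. For $h\in L^2(B')$ we can therefore apply \eqref{eq_holder} to $\G^th$ in $Z\setminus\ov{B'}$. With Young's inequality this gives
$$
\Big|\int_{B'}\G F\cdot h\,dx\Big|\le\|F\|_{L^2}\|\G^th\|_{L^2(\mathcal A)}
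\le\|F\|_{L^2}\big(e^{-k}\|h\|_{L^2}+Ce^{Mk}\|\G^th\|_{L^2(E_0)}\big).
$$
By the Hahn--Banach theorem the functional $(h,\G^th|_{E_0})\mapsto\int\G F\cdot h$ is represented by a pair $(e_k,f_k)\in L^2(B')\times L^2(E_0)$ with $\|e_k\|\le e^{-k}\|F\|$ and $\|f_k\|\le Ce^{Mk}\|F\|$. This means that $\G F=e_k+\G f_k$ in $B'$.
\end{proof}

\section{The Navier equation as a first order system}\label{sec_system}

\noindent
Consider a medium in an open set where $\mu\in C^{1,1}$. For a displacement $u=(u^1,u^2)$ put $u^\pm:=u^1\pm iu^2$, so that $\nabla\cdot u=\p u^++\db u^-$. Define
$$
G^+:=2\p(\mu u^+)+(\lambda+\mu)\nabla\cdot u,\qquad
G^-:=2\db(\mu u^-)+(\lambda+\mu)\nabla\cdot u,
$$
and $\mathcal Ju:=(u^-,G^+,u^+,G^-)$. We also use the coefficients
\begin{equation}\label{eq_ab}
a:=\frac1{4(\lambda+2\mu)}+\frac1{4\mu},\qquad b:=a-\frac1{2\mu},\qquad m:=2\db\mu,\qquad Q:=\frac{\Delta\mu-q}2 .
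\end{equation}
They are bounded, and both
$$
b=-\frac{\lambda+\mu}{4\mu(\lambda+2\mu)}\qquad\text{and}\qquad a^2-b^2=\frac1{4\mu(\lambda+2\mu)}
$$
are bounded away from zero. Let $P=D-V$, where
\begin{equation}\label{eq_V}
V:=\left(\begin{array}{cc|cc}
-am&b&-b\bar m&a\\
-bm^2&am&Q-a|m|^2&bm\\ \hline
-bm&a&-a\bar m&b\\
Q-a|m|^2&b\bar m&-b\bar m^2&a\bar m
\end{array}\right).
\end{equation}

\begin{lem}\label{lem_system}
For $u\in H^1_{loc}$ we have $P\mathcal Ju=\frac12\big(0,(Lu)^+,0,(Lu)^-\big)$.
\end{lem}

\begin{proof}
Let $F^+:=G^+-\bar mu^+$ and $F^-:=G^--mu^-$. Then $F^++F^-=2(\lambda+2\mu)(\p u^++\db u^-)$ and $F^+-F^-=2\mu(\p u^+-\db u^-)$. Hence
\begin{equation}\label{eq_rows}
\db u^-=bF^++aF^-,\qquad\p u^+=aF^++bF^-,
\end{equation}
which are the first and third rows. Splitting the stress into its trace free part and its trace, we get
$$
(Lu)^+=4\p(\mu\db u^+)+2\db\big((\lambda+\mu)\nabla\cdot u\big)+qu^+
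=2\big(\db G^+-m\,\p u^+-Qu^+\big).
$$
In the same way $(Lu)^-=2(\p G^--\bar m\,\db u^--Qu^-)$. Inserting \eqref{eq_rows} gives the other two rows.
\end{proof}

\begin{lem}\label{lem_ucp}
For any medium, an $H^1_{loc}$ solution of $Lu=0$ in a connected open set $O\subset\Omega$ that vanishes in a nonempty open subset vanishes in $O$.
\end{lem}

\begin{proof}
Let $O_0$ be the largest open subset in which $u=0$. By Lemmas \ref{lem_system} and \ref{lem_basic}, $\p O_0\cap O\subset\Sigma$. Suppose that a regular point lies in $\p O_0\cap O$, and take a small rectangle $U$ about it. Then $u$ vanishes in an open subset of one side, say $U^-$, and so in all of $U^-$. The equation is unaffected if we replace $\mu$ in $U^-$ by a $C^{1,1}$ extension of $\mu|_{U^+}$, keeping $\lambda+\mu$ fixed. Hence $u=0$ in $U$, a contradiction. So $\p O_0\cap O$ is finite, and a finite set does not disconnect $O$.
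\end{proof}

\noindent
The next lemma is the only link between the boundary value problem and the local analysis of sections \ref{sec_loc} and \ref{sec_gauge}.

\begin{lem}\label{lem_green}
Consider two non-resonant media whose shear moduli are $C^{1,1}$ near a closed disc $\ov Z\subset\Omega$. Assume that they agree in an open set $W$, and that $\mathcal R_1F=\mathcal R_2F$ in $W$ for all $F\in\F(W)$. Then the corresponding systems $P_j$ have Green operators $\G_j$ on $Z$ such that $\G_1f=\G_2f$ in $W\cap Z$, whenever $f$ has compact support in $W\cap Z$.
\end{lem}

\begin{proof}
We drop the index $j$ and extend $f\in L^2(Z)$ by zero. The first and third components of $P(0,\alpha,0,\beta)$ are $-(b\alpha+a\beta)$ and $-(a\alpha+b\beta)$. So there is a unique vector $\Xi f=(0,\alpha,0,\beta)$ for which they equal those of $f$, and $\Xi$ is a bounded matrix. Define $\mathcal Nf\in\F(Z)$ by
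$$
f-P\,\Xi f=\tfrac12\big(0,(\mathcal Nf)^+,0,(\mathcal Nf)^-\big),
$$
and set $\G f:=\Xi f-\mathcal J\mathcal R\mathcal Nf$ in $Z$. Since $L\mathcal RF=-F$, Lemma \ref{lem_system} gives $P\G f=f$.

Now let $f=P\varphi$ with $\varphi\in C_c^\infty(Z)$, and let $u$ be the displacement for which $u^-$ and $u^+$ are the first and third components of $\varphi$. These two components vanish both for $\varphi-\mathcal Ju-\Xi f$ and for its image under $P$. Hence $\varphi=\mathcal Ju+\Xi f$, and applying $P$ gives $Lu=\mathcal Nf$. As $u$ has compact support, $u=-\mathcal R\mathcal Nf$, and so $\G f=\varphi$.

If $f$ has compact support in $W\cap Z$, then $\Xi f$ and $\mathcal Nf\in\F(W)$ are the same for both media. Since $\mathcal J_1=\mathcal J_2$ in $W\cap Z$, the last claim follows.
\end{proof}

\section{Transfer of solutions and its localization}\label{sec_loc}

\noindent
In this section and the next we prove the following local result. It does not use the special form \eqref{eq_V}.

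\begin{thm}\label{thm_gauge}
Let $P_j=D-V_j$, $j=1,2$, have bounded coefficients and Green operators $\G_j$ on a disc $Z$. Let $E$ be an open disc and $p\in\p E\cap Z$. Assume that $V_1=V_2$ and $\G_1f=\G_2f$ in $E\cap Z$, for all $f\in L^2$ with compact support in $E\cap Z$. Then in a neighbourhood of $p$ there is a block diagonal matrix $g=\diag(g_+,g_-)$ of class $W^{1,4}$ such that
\begin{equation}\label{eq_gauge}
Dg=V_2g-gV_1,\qquad g=I\ \text{ in }E .
\end{equation}
\end{thm}

\noindent
We first normalize the geometry. If $z_0$ is the centre of $E$, we use the coordinate $\zeta=1-(p-z_0)/(z-z_0)$ near $p$. This multiplies $P_j$ by the matrix $\diag(\ov{z'(\zeta)}I,z'(\zeta)I)$, which commutes with block diagonal matrices. So the hypotheses and the conclusion are preserved. We may thus assume that $p=0$ and that $E\cap Z$ is replaced by $Z\setminus K$, where
$$
K:=\{z:|z-1|\le1\},\qquad K_s:=K\cap\{\Re z\le s\}.
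$$
Note that $\Re z\geq0$ on $K$ and $|z|\le\sqrt{2s}$ on $K_s$. We take $Z=B(0,4R)$ with $R<1/4$ so small that Lemma \ref{lem_basic} (b) and (d) apply in $Z$. Set
$$
Y:=B(0,3R),\qquad\cS:=\{\Psi\in L^2(Y):P_1\Psi=0\},
$$
and fix a disc $E_0\Subset Z\setminus(\ov Y\cup K)$.

Let $B'\Subset B''\subset Y$ be discs and let $\Psi\in L^2(B'')$ be a solution of $P_1$. Apply Lemma \ref{lem_runge} to $F=P_1(\chi\Psi)=(D\chi)\Psi$, where $\chi\in C_c^\infty(B'')$ equals one near $\ov{B'}$. This gives $\Psi_k\in\cS$ with
\begin{equation}\label{eq_runge}
\|\Psi-\Psi_k\|_{L^2(B')}\le Ce^{-k}\|\Psi\|_{L^2(B'')},\qquad
\|\Psi_k\|_{L^2(Y)}\le Ce^{Mk}\|\Psi\|_{L^2(B'')}.
\end{equation}

\subsection{Transfer with Runge approximation}

\begin{lem}\label{lem_T}
There is a disc $X\subset B(0,R)$ centred at $0$ such that for every $\Psi\in\cS$ there is a unique solution $T\Psi$ of $P_2$ in $X$ with $T\Psi=\Psi$ in $X\setminus K$. The map $T:\cS\to L^\infty(X)$ is linear and bounded, and for every $\eta>0$
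\begin{equation}\label{eq_carrier}
\sup_{X\cap K}|T\Psi|\le C_\eta\|\Psi\|_{L^2(Y\cap\{\Re y>-\eta\})}.
\end{equation}
\end{lem}

\begin{proof}
Let first $F\in L^2(\mathcal A)$, where $\mathcal A=\{2R\le|z|\le3R\}$, and take $f_k$ from Lemma \ref{lem_runge} for $\G_1$ and $B'=B(0,R)$. The functions $v_k:=\G_2(f_{k+1}-f_k)$ are solutions of $P_2$ in $Y$, and they equal $\G_1(f_{k+1}-f_k)$ outside $K$. Hence
$$
\|v_k\|_{L^2(Y)}\le Ce^{Mk}\|F\|_{L^2},\qquad\|v_k\|_{L^2(B'\setminus K)}\le Ce^{-k}\|F\|_{L^2}.
$$
Put $B_t:=B(-R/4,tR/4)$, so that $B_1\subset B'\setminus K$. We use interior estimates and the three circles inequality for $B_{1-\epsilon}$, $B_{1+\epsilon}$ and $B_2$. The exponent of the smallest disc tends to one as $\epsilon\to0$. So we can fix $\epsilon$, depending on $M$, such that $|v_k|\le Ce^{-k/2}\|F\|_{L^2}$ in $X:=B(0,\epsilon R/4)\subset B_{1+\epsilon}$. Thus $\G_2f_k$ converges uniformly in $X$ to a solution $T_0F$ of $P_2$. It satisfies $|T_0F|\le C\|F\|_{L^2}$, and $T_0F=\G_1F$ in $X\setminus K$.

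Now let $\Psi\in\cS$. Choose $\chi\in C_c^\infty(Y\cap\{\Re y>-\eta\})$ equal to one near $K\cap\ov{B(0,2R)}$. Write $P_1(\chi\Psi)=(D\chi)\Psi=F_0+F_1$, where $F_0$ is the restriction to $B(0,2R)$. Then $F_0$ has compact support in $Z\setminus K$, and $F_1\in L^2(\mathcal A)$. Set
$$
T\Psi:=\G_2F_0+T_0F_1+(1-\chi)\Psi\quad\text{in }X.
$$
In $X\setminus K$ this equals $\G_1P_1(\chi\Psi)+(1-\chi)\Psi=\Psi$. In $X$ we have $P_2((1-\chi)\Psi)=P_1((1-\chi)\Psi)=-F_0$, so that $P_2T\Psi=0$. Unique continuation shows that these two properties determine $T\Psi$. In particular $T$ is linear and independent of $\chi$. Finally \eqref{eq_carrier} follows from interior estimates for $\G_2F_0$ near $K\cap\ov X$, and the bound in $X\setminus K$ from those for $\Psi$.
\end{proof}

\subsection{A maximum principle for the transfer operator}
We call a real function $\psi(x,y)$ on an open subset of $\C^2$ \emph{doubly plurisubharmonic} if it is plurisubharmonic both as a function of $(x,y)$ and as a function of $(x,\bar y)$. Convex functions have this property, and it is preserved by sums, maxima and mollification. For smooth $\psi$ it means that
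\begin{equation}\label{eq_levi}
\psi_{x\bar x},\,\psi_{y\bar y}\ge0,\qquad
\psi_{x\bar x}\psi_{y\bar y}\ge\max\big(|\psi_{x\bar y}|^2,|\psi_{xy}|^2\big),
\end{equation}
where the subscripts denote complex derivatives. The proof of the next lemma follows the curvature computation in \cite{Be09}.

\begin{lem}\label{lem_weighted}
Let $U\Subset X$ be open, and let $\psi$ be smooth and satisfy \eqref{eq_levi} with strict inequalities near $\ov U\times\ov Y$. For $n>0$ and $x\in U$ put
$$
\|\Psi\|_x^2:=\int_Y|\Psi(y)|^2e^{-n\psi(x,y)}dy,\qquad
N_n(x)^2:=\sum_{i=1}^4\ \sup_{\Psi\in\cS,\ \|\Psi\|_x\le1}|(T\Psi)_i(x)|^2 .
$$
For all large $n$ and all real $\chi\in C_c^\infty(U)$ we have
$$
\int\chi^2N_n^2\,dx\le\int|\nabla\chi|^2N_n^2\,dx .
$$
\end{lem}

\begin{proof}
Let $(\cdot,\cdot)_x$ be the Hermitian product of $\|\cdot\|_x$, and let $\Pi_x$ be the corresponding orthogonal projection of $L^2(Y)$ onto $\cS$. Define $w_i(x)\in\cS$ by
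$$
(T\Psi)_i(x)=(\Psi,w_i(x))_x,\qquad\Psi\in\cS .
$$
Then $N_n^2=\sum_i\|w_i\|_x^2$. If $(e_k)$ is an orthonormal basis of $\cS\subset L^2(Y)$, then $\sum_k|Te_k|^2$ is bounded on $X$. Since $DTe_k=V_2Te_k$ and $D$ is elliptic, $\sum_k|\nabla Te_k|^2$ is integrable on $U$. The inner product depends smoothly on $x$, so it follows that $w_i\in H^1(U;\cS)$.

Let $i\in\{1,2\}$, $w:=\chi w_i$ and $\delta w:=\p_xw-n\psi_xw$. Integration by parts in $x$ gives
\begin{equation}\label{eq_bochner}
\int\|\delta w\|_x^2\,dx=\int\|\db_xw\|_x^2\,dx+n\iint\psi_{x\bar x}|w|^2e^{-n\psi}\,dy\,dx .
\end{equation}
We estimate the two orthogonal parts of $\delta w$. For $\Psi\in\cS$ we have
$$
(\Psi,\delta w)_x=\db\big(\chi(T\Psi)_i\big)=(\db\chi)(T\Psi)_i+\chi(V_2T\Psi)_i ,
$$
and hence, for almost every $x$ and with $C$ independent of $n$,
\begin{equation}\label{eq_proj}
\|\Pi_x\delta w\|_x^2\le C(\chi^2+|\nabla\chi|^2)N_n^2 .
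\end{equation}

For the other part we use H\"ormander's method \cite{Ho65} in the variable $y$. Let $\varphi\in C_c^\infty(Y)$ and take adjoints with respect to $(\cdot,\cdot)_x$. The integration by parts behind \eqref{eq_bochner} gives $\|D^*\varphi\|_x^2\ge n\int\psi_{y\bar y}|\varphi|^2e^{-n\psi}dy$. As $V_1$ is bounded, the same holds for $P_1^*$ up to a factor $1-Cn^{-1/2}$. By the Hahn--Banach theorem every $f\in L^2(Y)$ can therefore be written as $P_1v$, with
$$
\|v\|_x^2\le(1+Cn^{-1/2})\int_Y\frac{|f|^2}{n\psi_{y\bar y}}e^{-n\psi}dy .
$$
Since $w$ and $\p_xw$ take values in $\cS$, we have $P_1\delta w=-n(\psi_{x\bar y}w_+,\psi_{xy}w_-)$. With this choice of $f$ we get $\delta w-v\in\cS$, so that
\begin{equation}\label{eq_perp}
\|(1-\Pi_x)\delta w\|_x^2\le(1+Cn^{-1/2})\,n\int_Y
\frac{\max(|\psi_{x\bar y}|^2,|\psi_{xy}|^2)}{\psi_{y\bar y}}|w|^2e^{-n\psi}dy .
\end{equation}
We combine \eqref{eq_bochner}--\eqref{eq_perp} and use that \eqref{eq_levi} is strict. For some $c>0$ and all large $n$,
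$$
cn\int\chi^2\|w_i\|_x^2\,dx\le C\int(\chi^2+|\nabla\chi|^2)N_n^2\,dx .
$$
For $i\in\{3,4\}$ we exchange $\p_x$ and $\db_x$. This leaves the maximum in \eqref{eq_perp} unchanged, because $\psi$ is real. Summing over $i$ and taking $n$ large proves the claim.
\end{proof}

\noindent
For $0<r\le R$ and $s>0$ with $K_s\subset X$, we say that $\Loc(s,r)$ holds if there is a constant $C$ such that
$$
|T\Psi(x)|\le C\|\Psi\|_{L^2(B(x,r))},\qquad x\in K_s,\quad\Psi\in\cS .
$$

\begin{lem}\label{lem_max}
Let $0<s''<s'<s$, $K_s\subset X$ and $0<2r\le R$. Let $\psi\ge0$ be continuous and doubly plurisubharmonic near $K_s\times\ov Y$. Assume that
\begin{enumerate}
\item $\psi(x,x)=0$ for $x\in K_s$,
\item $|T\Psi(x)|\le C\|\Psi\|_{L^2(\{y\in Y:\,\psi(x,y)=0\})}$ for $x\in K_s\setminus K_{s'}$ and $\Psi\in\cS$,
\item $\psi(x,y)>0$ for $x\in K_{s''}$ and $y\in\ov Y\setminus B(x,r)$.
\end{enumerate}
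Then $\Loc(s'',2r)$ holds.
\end{lem}

\begin{proof}
By compactness it is enough to prove the estimate for $x$ near a fixed $x_0\in K_{s''}$. Put $B':=B(x_0,r)$ and $B'':=B(x_0,3r/2)$, and let $M$ be as in \eqref{eq_runge}. Let $c>0$ be the minimum of $\psi(x_0,\cdot)$ on $\ov Y\setminus B'$, and set $\epsilon:=c/(10M+10)$.

Choose a small neighbourhood $U\Subset X$ of $K_s$ with $\psi(x,x)<\epsilon$ on $\ov U$. Mollifying $\psi$ and adding a small multiple of $|x|^2+|y|^2$, we obtain a weight as in Lemma \ref{lem_weighted} that differs from $\psi$ by less than $\epsilon$. We define $N_n$ with this weight. Let $\chi\in C_c^\infty(U\cap\{\Re x<s\})$ equal one near $K_{s'}$. On $\supp\nabla\chi$ we have $N_n^2\le Ce^{3n\epsilon}$. Indeed, for $x\in K$ this follows from (2). For $x\notin K$ it follows from $T\Psi(x)=\Psi(x)$ and the interior estimate in a small disc on which $\psi(x,\cdot)<2\epsilon$. Lemma \ref{lem_weighted} now gives $\int\chi^2N_n^2\le Ce^{3n\epsilon}$.

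Choose $0<\delta<r$ such that $\chi(x)=1$ and $\psi(x,\cdot)\ge\psi(x_0,\cdot)-\epsilon$ for $x\in B(x_0,\delta)$. For $x\in B(x_0,\delta/2)$, $\Psi\in\cS$ and all large $n$ we obtain
\begin{equation}\label{eq_two}
|T\Psi(x)|^2\le C\int_{B(x_0,\delta)}N_n(x')^2\|\Psi\|_{x'}^2\,dx'
\le Ce^{5n\epsilon}\big(\|\Psi\|^2_{L^2(B')}+e^{-cn}\|\Psi\|^2_{L^2(Y)}\big).
\end{equation}
Let $\|\Psi\|_{L^2(B'')}=1$ and take $\Psi_k$ from \eqref{eq_runge}. We use \eqref{eq_two} with $n=(2M+2)k/c$, so that $5n\epsilon=k$. For $k\ge k_0$, with $k_0$ independent of $\Psi$, this gives
$$
|T(\Psi_{k+1}-\Psi_k)(x)|^2\le Ce^{-k}.
$$
It also gives $T(\Psi-\Psi_k)(x)\to0$. Since $|T\Psi_{k_0}(x)|\le C$, summation yields $|T\Psi(x)|\le C$. As $B''\subset B(x,2r)$, this is the required estimate.
\end{proof}

\subsection{Localization}
We apply Lemma \ref{lem_max} with two kinds of weights. The first gives $\Loc(s,r)$ with $r$ much smaller than $s$. The second halves $r$, at the price of decreasing $s$ by a multiple of $r$.

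\begin{prop}\label{prop_local}
There is an $s_1>0$ such that $\Loc(s_1,r)$ holds for every $r\in(0,R]$.
\end{prop}

\begin{proof}
\textit{Step 1.} Fix $s_0>0$ with $K_{s_0}\subset X$, and let $\eta>0$ be small. Let $d$ be the hyperbolic distance of the half plane $\{\Re z>-3\eta\}$, that is
$$
\cosh d(x,y)=1+\frac{|x-y|^2}{2(\Re x+3\eta)(\Re y+3\eta)} .
$$
As the curvature is negative, $d$ is geodesically convex on the product of two half planes. The product metric is K\"ahler for both of our complex structures, and geodesically convex functions on a K\"ahler manifold are plurisubharmonic \cite{GW73}. So $d$ is doubly plurisubharmonic. Put $\alpha:=6s_0^{-1}\log(1/\eta)$ and
$$
\psi(x,y):=\max\big\{0,\ d(x,y)-\alpha\Re x,\ -\beta(\Re y+\eta)\big\},
$$
where the middle entry is omitted for $\Re y<-2\eta$. We choose $\beta$ so large that the last entry is the largest near $\Re y=-2\eta$. Then $\psi$ is continuous and doubly plurisubharmonic near $K_{s_0}\times\ov Y$.

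We use Lemma \ref{lem_max} with $s=s_0$, $s'=s_0/2$ and $s''=\eta$. Condition (1) is clear. If $x,y\in Y$, $\Re x>s_0/2$ and $\Re y>-\eta$, then $d(x,y)\le3\log(1/\eta)\le\alpha\Re x$, and so $\psi(x,y)=0$. Thus (2) follows from \eqref{eq_carrier}. If $x\in K_\eta$ and $\psi(x,y)=0$, then $d(x,y)\le\alpha\eta\le1$, and
$$
|x-y|\le(\Re x+3\eta)(e^{d(x,y)}-1)\le8\alpha\eta^2 .
$$
We conclude that $\Loc(\eta,18\alpha\eta^2)$ holds. We fix $\eta$ so small that $18\alpha\eta^2\le\eta/68$.

\smallskip\noindent
\textit{Step 2.} We claim that
\begin{equation}\label{eq_halve}
\Loc(s,r)\ \text{ and }\ s>17r\quad\Longrightarrow\quad\Loc(s-17r,r/2).
\end{equation}
Put $\tau:=1/(8r)$, $s':=s-r$, $t:=y-x$ and $f(x,y):=r^{-1}te^{-\tau(x-s')}$. The function $f$ is holomorphic, so \eqref{eq_levi} holds for $|f|^2$ exactly when $|f_xf_y|\ge|ff_{xy}|$. This reads $|1+\tau t|\ge\tau|t|$, which is true for $|t|\le4r$. Hence
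$$
\psi:=\max\big\{0,\ |f|^2-1,\ \beta(|t|-2r)\big\}
$$
is doubly plurisubharmonic near $K_s\times\ov Y$, if $\beta$ is so large that the last entry is the largest for $|t|\ge3r$. Condition (1) is clear. If $\Re x>s'$ and $|t|\le r$, then $\psi=0$, so (2) follows from $\Loc(s,r)$. If $\Re x\le s-17r$ and $|t|\ge r/4$, then $|f|\ge e^2/4>1$. Lemma \ref{lem_max} proves \eqref{eq_halve}.

Iterating \eqref{eq_halve} decreases $s$ by less than $34r$ in total. Starting from Step 1 we obtain the claim with $s_1=\eta/2$.
\end{proof}

\section{The transfer operator as a gauge transformation}\label{sec_gauge}

\noindent
Let $X_1:=X\cap\{\Re x<s_1\}$. By Proposition \ref{prop_local}, and since $T\Psi=\Psi$ outside $K$,
\begin{equation}\label{eq_local}
|T\Psi(x)|\le C_r\|\Psi\|_{L^2(B(x,r))},\qquad x\in X_1,\quad0<r\le R.
\end{equation}
By \eqref{eq_runge}, a solution of $P_1$ in an open set $O\subset Y$ is locally an $L^2$-limit of elements of $\cS$. So $T$ extends to such solutions, and maps them to solutions of $P_2$ in $O\cap X_1$. The estimate \eqref{eq_local} persists when $B(x,r)\Subset O$. We have no control of $C_r$ as $r\to0$ so far, and we obtain it by studying a kernel.

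Let $\Phi$ and $\Theta$ be given by Lemma \ref{lem_basic} (d) for $P_1$. Define
$$
H(x,y):=T[\Phi(\cdot,y)](x),\qquad x\in X_1,\quad y\in Y\setminus\{x\},
$$
where $T$ acts on columns. By \eqref{eq_local} this function is continuous, and $T$ may be moved under integrals in $y$ away from $x$. Moreover $H=\Phi$ for $x\notin K$, and by continuity also for $x\in\p K$. If $\varphi\in H^1$ has compact support in $Y$ and $P_1\varphi=0$ near $x$, then applying $T$ to $\varphi=\int\Phi(\cdot,y)P_1\varphi(y)dy$ gives
\begin{equation}\label{eq_repr}
T\varphi(x)=\int H(x,y)P_1\varphi(y)\,dy .
\end{equation}
Taking $\varphi=0$ near $x$, we see that the rows of $H$ are solutions of $P_1^t$ in $y$. The columns are solutions of $P_2$ in $x$. Let $|H|$ denote the largest of the Euclidean norms of the four blocks. We then have
\begin{equation}\label{eq_H}
|\db_xH_{+\pm}|+|\p_xH_{-\pm}|+|\db_yH_{\pm+}|+|\p_yH_{\pm-}|\le C|H| .
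\end{equation}
We will use Lemma \ref{lem_basic} (a) together with \eqref{eq_H} on compact pieces of surfaces in $\{x\ne y\}$. This is justified by mollifying $H$ in $(x,y)$ and passing to the limit, since $H$ is continuous.

The diagonal blocks will be estimated on surfaces where $y$ is holomorphic in $x$. For the other blocks we need $y$ to be antiholomorphic in $x$. Given $x_0$, $t_0\neq0$ and a small $\epsilon\in\C$, consider
\begin{equation}\label{eq_disc}
x(\zeta):=x_0+t_0\zeta,\qquad y(\zeta):=x_0+t_0\big(1+(1+\bar\epsilon)\bar\zeta+\bar\zeta^2\big),\qquad t(\zeta):=y(\zeta)-x(\zeta).
\end{equation}
Taylor expansion gives $\log|t(\zeta)/t_0|=\Re(\epsilon\zeta)+|\zeta|^2+O(|\epsilon||\zeta|^2+|\zeta|^3)$. We fix an absolute constant $c\in(0,1/4]$ such that
\begin{equation}\label{eq_grow}
|t_0|\,e^{\Re(\epsilon\zeta)+|\zeta|^2/2}\le|t(\zeta)|\le2|t_0|,\qquad|\zeta|\le c,\quad|\epsilon|\le c/4 .
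\end{equation}
In particular $|t|\ge|t_0|/2$ for $|\zeta|\le c$, and $|t|\ge e^{c^2/4}|t_0|$ for $|\zeta|=c$. Along \eqref{eq_disc} the chain rule and \eqref{eq_H} give $|\db_\zeta H_{+-}|+|\p_\zeta H_{-+}|\le C|t_0||H|$. So for either of these two blocks
\begin{equation}\label{eq_off}
|t_0||H_{\pm\mp}(x_0,x_0+t_0)|\le e^{-c^2/4}\max_{|\zeta|=c}|t||H_{\pm\mp}|+C|t_0|\max_{|\zeta|\le c}|t||H| ,
\end{equation}
as long as the disc stays in the domain of $H$.

\begin{lem}\label{lem_growth}
There are $s_2\in(0,s_1)$ and $r_0>0$ such that $|H(x,y)|\le C|x-y|^{-5/4}$ for $x\in K_{s_2}$ and $0<|x-y|\le r_0$.
\end{lem}

\begin{proof}
Let $C_0>0$ be a bound for $|x-y||\Phi(x,y)|$. For $s<s_1$ and small $r$ put
$$
\M(s,r):=\max\Big(C_0,\ \max\big\{|t||H(x,x+t)|:x\in K_s,\ r\le|t|\le2r\big\}\Big).
$$
Let $C_1:=1+4/c$. We claim that, if $s$ is small enough and $C_1r<s$, then
\begin{equation}\label{eq_iter}
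\M(s-C_1r,r/2)\le2^{1/4}\M(s,r).
\end{equation}
Starting from $s=2s_2$ and $r_0=s_2/(2C_1)$, this gives $\M(s_2,2^{-k}r_0)\le C2^{k/4}$, which is the lemma.

To prove the claim set $\tau:=c/(4r)$, $s':=s-r$ and $h(x):=re^{\tau(\Re x-s')}$. Let $\M^*$ be the larger of $\M(s,r)$ and the maximum of $|t||H(x,x+t)|$ on the compact set
$$
\mathcal O:=\{(x,t):x\in K_{s'},\ h(x)\le|t|\le r\}.
$$
Since $h\le r/2$ on $K_{s-C_1r}$, it suffices to show that $\M^*\le2^{1/4}\M(s,r)$. Distinguishing the cases $x\notin K$, $|t|\ge r$ and $(x,t)\in\mathcal O$, we see that
\begin{equation}\label{eq_star}
|t||H(x,x+t)|\le\M^*\quad\text{if }x\in X,\quad\Re x\le s,\quad h(x)\le|t|\le2r .
\end{equation}
We may assume that $\M^*$ is attained at a point $(x_0,t_0)\in\mathcal O$, by one of the four blocks.

Take $\epsilon=\tau t_0$ in \eqref{eq_disc}. Then $h(x(\zeta))=h(x_0)e^{\Re(\epsilon\zeta)}$, so by \eqref{eq_grow} the whole disc $|\zeta|\le c$ lies in the region described in \eqref{eq_star}. By \eqref{eq_off},
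$$
|t_0||H_{\pm\mp}(x_0,x_0+t_0)|\le(e^{-c^2/4}+Cr)\M^*<\M^* .
$$
Hence the maximum is attained by a diagonal block.

Now let $t(x):=t_0e^{\tau(x-x_0)}$, and let $\Re x=s^*$ be the line on which $|t(x)|=r$. The ratio $|t(x)|/h(x)$ is constant and at least one. So $\Re x_0\le s^*\le s'$, and $(x,t(x))\in\mathcal O$ for $x\in K_{s^*}$. Let $w(x)$ be either $t(x)H_{++}(x,x+t(x))$ or $t(x)\ov{H_{--}(x,x+t(x))}$. By \eqref{eq_H} and $\tau|t|\le1$ we have $|\db w|\le C\M^*$ in $K_{s^*}$. At a point of $\p K_{s^*}$ either $x\in\p K$ or $|t(x)|=r$, so $|w|\le\M(s,r)$ there. Lemma \ref{lem_basic} (a) gives
$$
\M^*\le\M(s,r)+C\sqrt s\,\M^* ,
$$
with $C$ independent of $s$ and $r$. For small $s$ this proves \eqref{eq_iter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gauge}]
Let $x\in K_{s_2}$, and let $\Psi$ be a solution of $P_1$ near $x$ with $\Psi(x)=0$. Take $\chi\in C_c^\infty(B(x,2\delta))$ with $\chi=1$ in $B(x,\delta)$ and $|\nabla\chi|\le C/\delta$. We have $|\Psi|\le C\delta^{1/2}$ on $\supp\chi$. So \eqref{eq_repr} with $\varphi=\chi\Psi$ and Lemma \ref{lem_growth} give
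$$
|T\Psi(x)|\le C\delta^{-5/4}\delta^{-1}\delta^{1/2}\delta^2=C\delta^{1/4}.
$$
Thus $T\Psi(x)=0$. For a general solution we apply this to $\Psi-\Theta\,\Theta(x)^{-1}\Psi(x)$. It follows that
$$
T\Psi=g\Psi\quad\text{in }X\cap\{\Re x<s_2\},\qquad g:=(T\Theta)\Theta^{-1}\in W^{1,4}_{loc},
$$
and $g=I$ outside $K$.

In particular $H(x,y)=g(x)\Phi(x,y)$, so that $\pi|x-y||H_{\pm\mp}(x,y)|\to|g_{\pm\mp}(x_0)|$ as $x,y\to x_0$. Letting $t_0\to0$ in \eqref{eq_off}, with $\epsilon=0$, we get $|g_{\pm\mp}(x_0)|\le e^{-c^2/4}|g_{\pm\mp}(x_0)|$. So $g$ is block diagonal. Therefore
$$
0=P_2(g\Theta)=(Dg+gV_1-V_2g)\Theta ,
$$
which is \eqref{eq_gauge}.
\end{proof}

\section{Determination of the material parameters}\label{sec_main}

\noindent
We can now state and prove the main result.

\begin{thm}\label{thm_main}
Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain, let $\Gamma_D\subset\p\Omega$ be closed, and let $\Gamma\subset\p\Omega\setminus\Gamma_D$ be nonempty and open. For $j=1,2$ let $\mu_j,\lambda_j+\mu_j,\rho_j\in L^\infty_+(\Omega)$, with $\mu_j$ piecewise $C^{1,1}$. Let $\omega\in\R$ be such that both media $(\lambda_j,\mu_j,\omega^2\rho_j)$ are non-resonant. If $\Lambda_1=\Lambda_2$ on $L^2(\Gamma)^2$, then
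$$
\lambda_1=\lambda_2,\qquad\mu_1=\mu_2,\qquad\omega^2\rho_1=\omega^2\rho_2\qquad\text{a.e. in }\Omega .
$$
In particular, if $\omega\neq0$, then $\Lambda$ determines each of the three sets in \eqref{eq_supports}.
\end{thm}

\subsection{From boundary loads to interior sources}
As in \cite{AV05} we enlarge the domain. Let $\Sigma_j$ be the interface set of $\mu_j$, and choose a point of $\Gamma$ that is regular for both. In coordinates centred there, $\Omega$ is locally $\{x_2>\phi(x_1)\}$. For a small $\epsilon>0$ we attach the set
$$
\Omega_0:=\{\phi(x_1)-\epsilon+|x_1|<x_2<\phi(x_1)\}
$$
and the open arc between $\Omega_0$ and $\Omega$. This gives a Lipschitz domain $\tilde\Omega$, clamped on the same set $\Gamma_D$. We extend both media by $(\lambda,\mu,q)=(1,1,i)$ in $\Omega_0$, and add $\p\Omega_0$ to the $\Sigma_j$. From now on $\V$, $\mathcal B_j$ and $\mathcal R_j$ refer to $\tilde\Omega$, and a superscript $\Omega$ marks the original objects.

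Every medium on $\tilde\Omega$ for which $\Im q$ is the characteristic function of $\Omega_0$ is non-resonant. Indeed, $\Im \mathcal B(u,\bar u)=0$ forces $u=0$ in $\Omega_0$, and Lemma \ref{lem_ucp} applies. We call two such media \emph{matched} if they agree in $\Omega_0$ and $\mathcal R_1F=\mathcal R_2F$ in $\Omega_0$ for all $F\in\F(\Omega_0)$.

\begin{lem}\label{lem_matched}
If $\Lambda_1=\Lambda_2$, then the extended media are matched.
\end{lem}

\begin{proof}
Let $F\in\F(\Omega_0)$, $u_1:=\mathcal R_1F$ and $\ell:=\mathcal B_1^\Omega(u_1,\cdot)\in(\V^\Omega)^*$. If $v\in\V^\Omega$ vanishes on $\Gamma$, then its extension by zero lies in $\V$, and so $\ell(v)=0$. By the Hahn--Banach theorem $\ell$ is a limit of functionals $v\mapsto\int_\Gamma g\cdot v\,dS$ with $g\in L^2(\Gamma)^2$. Hence the solution $u_2\in\V^\Omega$ of $\mathcal B_2^\Omega(u_2,\cdot)=\ell$ equals $u_1$ on $\Gamma$. Extended by $u_1$ in $\Omega_0$, it belongs to $\V$ and satisfies $\mathcal B_2(u_2,\cdot)=F$.
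\end{proof}

\noindent
For matched media, consider the largest open subset of $\tilde\Omega$ in which they agree almost everywhere. Let $W$ be its component containing $\Omega_0$, and let $S:=\p W\cap\tilde\Omega$. We have to show that $S$ is empty.

\begin{lem}\label{lem_W}
For matched media the following holds.
\begin{enumerate}
\item $\mathcal R_1F=\mathcal R_2F$ in $W$ for all $F\in\F(W)$.
\item $(\mathcal B_1-\mathcal B_2)(\mathcal R_1F_1,\mathcal R_2F_2)=0$ for all $F_1,F_2\in\F(W)$.
\item Two media obtained from these by a common change of $\lambda$ and $\mu$ in $W$ are again matched.
\end{enumerate}
\end{lem}

\begin{proof}
The difference $u:=\mathcal R_1F-\mathcal R_2F$ solves $L_1u=0$ in $W$. So (1) holds for $F\in\F(\Omega_0)$, by Lemma \ref{lem_ucp}. For $F\in\F(W)$ and $F_0\in\F(\Omega_0)$ the symmetry of $\mathcal B_j$ then gives $F_0(u)=F(\mathcal R_1F_0-\mathcal R_2F_0)=0$. Thus $u=0$ in $\Omega_0$, and hence in $W$. The expression in (2) equals $F_1(\mathcal R_2F_2-\mathcal R_1F_2)$, which vanishes by (1).

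In (3) the new forms are $\mathcal B_j-\mathcal B'$, where $\mathcal B'$ is an integral over $W$. Let $(\mathcal B_1-\mathcal B')(u_1,\cdot)=F\in\F(\Omega_0)$. Then $u_1=\mathcal R_1F'$, where $F':=F+\mathcal B'(u_1,\cdot)\in\F(W)$. By (1), $u_2:=\mathcal R_2F'$ equals $u_1$ in $W$, and therefore $(\mathcal B_2-\mathcal B')(u_2,\cdot)=F$.
\end{proof}

\subsection{Separating the three parameters}
Here the structure of \eqref{eq_V} removes the gauge.

\begin{lem}\label{lem_interior}
For matched media, $S$ contains no point near which both $\mu_1$ and $\mu_2$ are $C^{1,1}$.
\end{lem}

\begin{proof}
Suppose that there is such a point. Take a point of $W$ very close to it, and the largest disc $E\subset W$ centred there. Then $\p E$ contains a point $p\in S$ near which both $\mu_j$ are $C^{1,1}$. By Lemmas \ref{lem_W} and \ref{lem_green} we can apply Theorem \ref{thm_gauge} to the matrices $V_j$ given by \eqref{eq_V}. We obtain $g$ in a disc about $p$, and we set
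$$
w:=\big(g_+-I,\ \ov{g_-}-I,\ \mu_1-\mu_2\big).
$$
The upper right block of \eqref{eq_gauge} reads $(V_2)_{+-}\,g_-=g_+(V_1)_{+-}$. Hence $|(V_1-V_2)_{+-}|\le C|w|$ almost everywhere. We go through the entries of this block.

The entry $a$ gives $|a_1-a_2|\le C|w|$, and then \eqref{eq_ab} gives $|b_1-b_2|\le C|w|$. Since $b$ is bounded away from zero, the entry $bm$ gives $|m_1-m_2|\le C|w|$. Finally the entry $Q-a|m|^2$ gives $|Q_1-Q_2|\le C|w|$. Thus $|V_1-V_2|\le C|w|$, and by \eqref{eq_gauge} also $|Dg|\le C|w|$. As $2\db(\mu_1-\mu_2)=m_1-m_2$, we arrive at
$$
|\db w|\le C|w| .
$$
Now $w$ vanishes in $E$, so $w=0$ near $p$ by Lemma \ref{lem_basic} (b). There we get $\mu_1=\mu_2$, $a_1=a_2$ and $Q_1=Q_2$. By \eqref{eq_ab} also $\lambda_1=\lambda_2$ and $q_1=q_2$. This contradicts $p\in\p W$.
\end{proof}

\subsection{Crossing a jump of the shear modulus}

\begin{lem}\label{lem_interface}
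Consider matched media. Let a Lipschitz graph $\gamma$ divide a rectangle $U\Subset\tilde\Omega$ into Lipschitz domains $U^\pm$, with $U^-\subset W$. Assume that $\mu_j=\hat\mu_j$ in $U^+$, where $\hat\mu_j\in C^{1,1}(\R^2)$. Then $\dot\mu:=\hat\mu_1-\hat\mu_2$ and $\nabla\dot\mu$ vanish on $\gamma$.
\end{lem}

\begin{proof}
We put an arbitrary point of $\gamma$ at the origin, with $U^+$ above the graph. For small $\delta>0$ let $u_\delta:=\nabla\Re(z+i\delta)^{-1}$. This real field is divergence free and has a symmetric Jacobian. In $U^+$ we have $|z+i\delta|\asymp|z|+\delta$, and so
$$
|u_\delta|\asymp(|z|+\delta)^{-2},\qquad|\hat\nabla u_\delta|\asymp(|z|+\delta)^{-3},\qquad\|u_\delta\|_{L^2(U^+)}\le C\delta^{-1}.
$$
Moreover, in $U^+$,
$$
L_ju_\delta=2\nabla(u_\delta\cdot\nabla\mu_j)-2(\nabla^2\mu_j)u_\delta+q_ju_\delta ,
$$
which is $O(\delta^{-1})$ in $H^{-1}(U^+)$. Fix a real $\chi\in C_c^\infty(U)$ equal to one near $0$, and let $w_\delta\in C_c^\infty(U)$ agree with $\chi u_\delta$ in $U^+$. If $v\in\V$ vanishes in $U^-$, then $\chi v\in H^1_0(U^+)$. Moving $\chi$ from $u_\delta$ to $v$ costs $O(\|v\|_{H^1})$, so that
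$$
|\mathcal B_j(w_\delta,v)|\le C\delta^{-1}\|v\|_{H^1}.
$$
Extend this functional of $v$ to an $F_j\in\V^*$ with the same bound, and put $u_j:=w_\delta-\mathcal R_jF_j$. Then $\|u_j-w_\delta\|_{H^1}\le C\delta^{-1}$. Furthermore $\mathcal B_j(u_j,v)$ depends only on $v|_{U^-}$. The restriction map $\V\to H^1(U^-)^2$ is onto, so $\mathcal B_j(u_j,\cdot)\in\F(U^-)\subset\F(W)$. By Lemma \ref{lem_W}, $(\mathcal B_1-\mathcal B_2)(u_1,u_2)=0$.

The media agree in $U^-$, and $\nabla\cdot w_\delta$ is bounded in $U^+$ uniformly in $\delta$. So the terms with $\lambda_1-\lambda_2$ and $q_1-q_2$ in this identity are $O(\delta^{-2})$, and we obtain
\begin{equation}\label{eq_sing}
\Big|\int_{U^+}\dot\mu\,|\hat\nabla w_\delta|^2dx\Big|\le C\delta^{-1}\|\dot\mu\,\hat\nabla w_\delta\|_{L^2(U^+)}+C\delta^{-2}.
\end{equation}
If $\dot\mu(0)\ne0$, the left side is at least $c\delta^{-4}$ and the right side is $O(\delta^{-3})$. Hence $\dot\mu=0$ on $\gamma$.

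It follows that $|\dot\mu|\le C|z|$, so the right side of \eqref{eq_sing} is $O(\delta^{-2})$. Suppose that $\nabla\dot\mu(0)\neq0$. Near $0$ the zero set of $\dot\mu$ is then a $C^1$ arc that contains $\gamma$, and so coincides with it. Thus $\dot\mu$ has a fixed sign in $U^+$ near $0$, and $|\dot\mu|\ge c\operatorname{dist}(\cdot,\gamma)$ there. A disc $B(i\delta,c\delta)\subset U^+$ shows that the left side of \eqref{eq_sing} is at least $c'\delta^{-3}$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The extended media are matched by Lemma \ref{lem_matched}. Suppose that $S\ne\emptyset$. By Lemma \ref{lem_interior}, $S\subset\Sigma_1\cup\Sigma_2$. The set $S$ has no isolated point, since the media would agree almost everywhere near it. So $S$ remains nonempty after we discard the finitely many non-regular points of $\Sigma_1$ and $\Sigma_2$.

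If one of the remaining points lies in only one $\Sigma_j$, say in $\Sigma_1$, we call it $p$ and take a rectangle $U$ for $\Sigma_1$ about $p$ with $\ov U\cap\Sigma_2=\emptyset$. Otherwise all of them lie in $\Sigma_1\cap\Sigma_2$. We then let $p$ be any of them, and take a rectangle $U$ for $\Sigma_1$ that contains no discarded point. In both cases we may assume that $U\Subset\tilde\Omega$, and we have $S\cap U\subset\gamma:=\Sigma_1\cap U$.

Each side $U^\pm$ is therefore contained in $W$ or disjoint from $W$. At least one side lies in $W$, because $p\in\p W$. They cannot both do so, since $\gamma$ has measure zero. So we may assume that $U^-\subset W$ and $U^+\cap W=\emptyset$, and then $\gamma\subset S$. In the second case this gives $\gamma\subset\Sigma_2$. Since $\Sigma_2$ is a simple arc near $p$, it coincides with $\gamma$ there. After shrinking $U$ we see in both cases that the $\mu_j$ are restrictions of $C^{1,1}$ functions on each side, and Lemma \ref{lem_interface} applies.

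Take a smaller rectangle $U_0\Subset U$ about $p$, on whose closure $\hat\mu_1>0$. In $U_0\cap U^-$ we replace the common shear modulus by $\hat\mu_1$, keeping $\lambda+\mu$ fixed. By Lemma \ref{lem_W} the new media are matched, and $W$ is unchanged. In $U_0$ the new shear moduli are $\hat\mu_1$ and $\hat\mu_1-\mathbf 1_{U^+}\dot\mu$. Both are $C^{1,1}$, because $\dot\mu$ and $\nabla\dot\mu$ vanish on $\gamma$. As $p\in S$, this contradicts Lemma \ref{lem_interior}. Hence $S=\emptyset$ and $W=\tilde\Omega$.
\end{proof}

\section{Appendix}

\subsection{Estimates for first order systems}
Here we prove Lemma \ref{lem_basic}. The Cauchy transform
$$
\mathcal Cf(z):=\frac1\pi\int_O\frac{f(y)}{z-y}\,dy
$$
of a bounded function is continuous, lies in $W^{1,4}(O)$, and satisfies $\db\mathcal Cf=f$ and $|\mathcal Cf|\le2\diam(O)\|f\|_{L^\infty}$ on $\ov O$.

Part (a) is the maximum principle for the holomorphic vector $w-\mathcal C\db w$.

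For (b) write $\db w=Aw$, where $A:=(\db w)w^*/|w|^2$ if $w\ne0$ and $A:=0$ otherwise. The operator norm of $A$ is at most $C_0$. A Neumann series solves $\Theta_0=I+\mathcal C(A\Theta_0)$ with $\|\Theta_0-I\|\le1/2$. Then $h:=\Theta_0^{-1}w$ is holomorphic and has the stated bounds.

For (c), the ellipticity of $D$ gives first $\Psi\in H^1_{loc}\subset L^4_{loc}$ and then $\Psi\in W^{1,4}_{loc}$.

For (d) let $\G_0$ be the integral operator on $Z$ whose kernel is the leading term in the statement. It is a Green operator for $D$, and its norms on $L^2$ and $L^\infty$ are $O(\diam Z)$. Put $\Theta:=\sum_{k\ge0}(\G_0V)^kI$ and $\G:=\sum_{k\ge0}(\G_0V)^k\G_0$. For small $Z$ these series converge, $\Theta$ is uniformly close to $I$, and the required identities follow by telescoping. The kernel of $\G_0V\G_0$ has at most a logarithmic singularity, and
$$
\int_Z|x-z|^{-1}|z-y|^{-1/2}dz\le C(\diam Z)^{1/2}\le C\diam(Z)\,|x-y|^{-1/2}.
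$$
So the kernels of the terms with $k\ge1$, multiplied by $|x-y|^{1/2}$, are bounded by a convergent geometric series. Each of them is continuous for $x\ne y$. Applying $P$ to the series of kernels gives $P\Phi(\cdot,y)=\delta_yI$. This proves (d).

\end{document}
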